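\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,esint,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{{\sf X}}
\newcommand{\Y}{{\sf Y}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ppi}{{\boldsymbol\pi}}
\newcommand{\e}{{\rm e}}
\renewcommand{\d}{{\rm d}}
\newcommand{\D}{{\rm D}_{\ppi}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hp}{\mathscr H^{1,2}(\ppi)}
\newcommand{\Wp}{\mathscr W^{1,2}(\ppi)}
\newcommand{\Lp}{\mathscr L^2(\ppi)}
\newcommand{\Hh}{\mathcal H^h}
\newcommand{\Test}{{\rm Test}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
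\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{On the existence of parallel transport on $\sf RCD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that parallel transport exists along flows of Sobolev vector fields on any $\RCD(K,\infty)$ space, and deduce that every such space has constant dimension. Along arbitrary Lipschitz test plans existence can fail: on $\RCD(K,N)$ spaces, collapsed or not, it holds if and only if almost no curve of the plan touches the boundary.
\end{abstract}
\tableofcontents

\section{Introduction}
The second order calculus of Gigli \cite{G18} equips every $\RCD(K,\infty)$ space with a covariant derivative. In \cite{GP} Gigli and Pasqualetto used it to define parallel transport along a Lipschitz test plan $\ppi$. They introduced two Sobolev spaces $\Hp\subset\Wp$ of vector fields along $\ppi$, the first by closure and the second by duality, and called an element of $\Hp$ parallel if its convective derivative vanishes. They proved uniqueness in general, and existence on $\RCD(K,N)$ spaces having an almost orthogonal base with bounded covariant derivatives. They expected existence to hold on every $\RCD$ space, and observed that this would force the dimension of the tangent module to be constant.

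For $N<\infty$, constancy of the dimension was then proved by Bru\`e and Semola \cite{BS}, extending a theorem of Colding and Naber \cite{CN}. For $N=\infty$ we only know of results under further assumptions, such as rectifiability \cite{BGe}. The best existence result for parallel transport that we are aware of is due to Caputo, Gigli and Pasqualetto \cite{CGP}. It concerns \emph{non-collapsed} $\RCD(K,N)$ spaces and plans induced by Sobolev vector fields with bounded divergence, and produces a solution in a space lying between $\Hp$ and $\Wp$. Both \cite{BS} and \cite{CGP} rest on the Lusin--Lipschitz regularity of Lagrangian flows, obtained there with finite dimensional tools.

\bigskip

In this paper we return to the existence question of \cite{GP}. We obtain the following results.
\begin{itemize}
\item[i)] On every $\RCD(K,\infty)$ space, parallel transport exists along any test plan driven by a bounded vector field with covariant derivative and divergence in $L^2$, and for these plans $\Hp=\Wp$ (Theorem \ref{thm:flow}). With respect to \cite{CGP}, this removes the non-collapsing assumption, the dimension bound and the $L^\infty$ bound on the divergence.
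\item[ii)] The tangent module of every $\RCD(K,\infty)$ space has constant, possibly infinite, dimension (Theorem \ref{thm:dim}).
\item[iii)] For general Lipschitz test plans the expectation of \cite{GP} is false, already on the interval $[0,1]$ (Proposition \ref{prop:interval}).
\item[iv)] In finite dimension the boundary is the only obstruction. Let $\partial\X$ be the set of points of an $\RCD(K,N)$ space at which some tangent is a Euclidean half-space with the Lebesgue measure. Parallel transport exists along a Lipschitz test plan if and only if almost every curve avoids $\partial\X$ (Theorem \ref{thm:plans}). Thus it exists along all of them if and only if $\partial\X$ is negligible for the codimension one Hausdorff measure $\Hh$. It always exists along those concentrated on geodesics, endpoints included (Corollaries \ref{cor:all} and \ref{cor:geo}).
\end{itemize}
Item (iv) depends on a structural fact:
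\begin{itemize}
\item[v)] In an $\RCD(K,N)$ space of essential dimension $n$, $\Hh$-almost every point is either $n$-regular or in $\partial\X$ (Theorem \ref{thm:structure}).
\end{itemize}
This is well known for non-collapsed spaces (see \cite{BNS}). In the collapsed case, Bru\`e, Pasqualetto and Semola \cite{BPS} proved that perimeter measures are concentrated on the $n$-regular set. That is not enough here, because test plans also detect sets which no perimeter measure charges, such as the boundary itself.

\bigskip

Let us outline the arguments. By duality, existence in $\Hp$ amounts to showing that a weak solution $Z$ which vanishes at the final time is zero. For (i) we test $Z$ against $\sqrt\eps\,\nabla(1-\eps\Delta)^{-1}f_t$, where $f_t$ is transported by the vector field $b$ and at a given time $s$ equals the oscillating function $e^{ih/\sqrt\eps}-1$. At time $s$ this field points in the direction of $\nabla h$. A commutator estimate in the spirit of DiPerna--Lions \cite{DL} and Ambrosio--Trevisan \cite{AT} shows that, as $\eps\downarrow0$, its convective derivative is bounded by $C(|\nabla b|+|\dv b|)$, \emph{independently of $h$ and $s$}. Gronwall's lemma then applies along almost every curve. No regularity of the flow map is used.

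For (iv) we look at the rank of the gradients of test functions at $\Hh$-almost every point. This is the dimension of the capacitary tangent module of \cite{DGP}; Brena and Gigli \cite{BG} pointed out that it drops on the boundary of a smooth manifold. We show that parallel transport exists exactly when the rank does not drop along the curves. Two blow-ups and a Rellich-type identity then show that, up to an $\Hh$-negligible set, it can drop only on $\partial\X$.

\medskip

For $N=\infty$ we do not characterize the plans admitting parallel transport, and in particular we do not treat $W_2$-geodesics. Nor do we compare this notion with Petrunin's \cite{Pe}, or with the stochastic one whose study on $\RCD$ spaces is announced in \cite{Mi}.

\section{Some preliminary notions}
We use the language of \cite{G18}. Reference measures have full support, and the spaces under study are not reduced to a point.

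\subsection{Calculus tools}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space with heat flow $P_t$. We give $D(\Delta)$ the graph norm, and $\Test(\X)$ is its dense subspace of bounded Lipschitz functions with $\Delta f\in W^{1,2}(\X)$. The gradient is continuous from $D(\Delta)$ to $H^{1,2}_C(T\X)$, and for $f\in D(\Delta)$ we have $|\nabla f|\in W^{1,2}(\X)$ with $|\nabla|\nabla f||\le|\Hess f|$ \cite{G18,DGP}. If $f\in\Test(\X)$ and $b\in W^{1,2}_C(T\X)$ is bounded, then $\la b,\nabla f\ra\in W^{1,2}(\X)$ and
\begin{equation}\label{eq:prod}
\d\la b,\nabla f\ra=\Hess f(b,\cdot)+\la\nabla_\cdot\, b,\nabla f\ra,
\end{equation}
see \cite{G18} and \cite[Section 2.1]{CGP}. By \cite{AGS,Sa}, $\Lip(P_tf)\le C_K(t\wedge1)^{-1/2}\|f\|_\infty$ and $|\nabla P_tf|\le e^{-Kt}P_t|\nabla f|$.

For $\eps\in(0,1]$ let $R_\eps:=(1-\eps\Delta)^{-1}=\int_0^\infty e^{-r}P_{\eps r}\,\d r$. If $f\in W^{1,2}\cap L^\infty(\X)$, then $u:=R_\eps f$ is a test function and
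\begin{equation}\label{eq:res}
|u|+\sqrt\eps\,|\nabla u|+\eps|\Delta u|\le C_K\|f\|_\infty.
\end{equation}

\subsection{Vector fields along a test plan}
We recall from \cite{GP} what we need. A \emph{Lipschitz test plan} is a probability measure $\ppi$ on $C([0,1],\X)$, concentrated on $L$-Lipschitz curves for some $L$, such that $(\e_t)_*\ppi\le C\mm$ for all $t$, where $\e_t(\gamma):=\gamma_t$. Its speed is denoted by $\ppi'_t\in\e_t^*L^2(T\X)$. The Hilbert space $\Lp$ of square integrable fields $t\mapsto V_t\in\e_t^*L^2(T\X)$ is the pullback of $L^2(T\X)$ through $(\gamma,t)\mapsto\gamma_t$.

For $w\in W^{1,2}_C(T\X)$, let ${\rm Cov}_t(w)$ be the covariant derivative of $w$ in the direction $\ppi'_t$. It satisfies $|{\rm Cov}_t(w)|\le L|\nabla w|\circ\e_t$, and equals $\e_t^*(\nabla_bw)$ if $\ppi'_t=\e_t^*b$. Test vector fields along $\ppi$ are finite sums of terms $\varphi(t)\chi_A\e_t^*w$, with $\varphi$ Lipschitz, $A$ Borel and $w=g\nabla f$, $f,g\in\Test(\X)$. The convective derivative $\D$ of such a term is $\chi_A(\varphi'\e_t^*w+\varphi\,{\rm Cov}_t(w))$. Integration by parts extends $\D$ to the space $\Wp$, and $\Hp$ is the closure of the test fields in the graph norm. The following facts are contained in \cite[Section 3.4]{GP}.
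\begin{itemize}
\item[(P1)] Each $W\in\Hp$ has a value $W_t\in\e_t^*L^2(T\X)$ at every $t$, which depends continuously on $W$.
\item[(P2)] For $V,W\in\Hp$ the map $t\mapsto\la V_t,W_t\ra$ is in $W^{1,1}([0,1],L^1(\ppi))$, with derivative $\la\D V,W\ra+\la V,\D W\ra$.
\item[(P3)] $\Hp$ contains $t\mapsto\e_t^*w$ for every $w\in H^{1,2}_C(T\X)$ and is stable under multiplication by $\varphi(t)\chi_A$, with the expected derivatives.
\end{itemize}
By (P3) and density, if $w\in W^{1,2}([0,1],H^{1,2}_C(T\X))$ then $t\mapsto\e_t^*w_t$ is in $\Hp$ and has derivative $\e_t^*\partial_tw_t+{\rm Cov}_t(w_t)$.

A \emph{parallel transport} is a field $V\in\Hp$ with $\D V=0$. We say that $\ppi$ \emph{admits parallel transport} if for every $t_0\in[0,1]$ and $\bar V\in\e_{t_0}^*L^2(T\X)$ there is a (necessarily unique) parallel transport with $V_{t_0}=\bar V$.

\begin{definition}[Defect field]
A field $Z\in\Lp$ is a \emph{defect field} if it is orthogonal to $\D W$ for every $W\in\Hp$ with $W_0=0$.
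\end{definition}

\begin{lemma}[Duality]\label{le:dual}
Let $\ppi$ be a Lipschitz test plan.
\begin{itemize}
\item[i)] If $Z$ is a defect field, there is a set of full measure of times $s$ for which
\begin{equation}\label{eq:defect}
\la Z_s,W_s\ra=-\int_s^1\la Z_t,\D W_t\ra\,\d t\quad\ppi\text{-a.e.},\qquad\text{for every }W\in\Hp.
\end{equation}
\item[ii)] If neither $\ppi$ nor its time reversal has a non-zero defect field, then $\ppi$ admits parallel transport.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf (i)} Test $Z$ against $\varphi\chi_AW$, with $\varphi(0)=0$. By Fubini's theorem,
\[
\int_0^1\varphi'(s)\int_A\Big(\la Z_s,W_s\ra+\int_s^1\la Z_t,\D W_t\ra\,\d t\Big)\d\ppi\,\d s=0.
\]
Since $\varphi'\in L^\infty$ and $A$ are arbitrary, the identity holds for a.e.\ $s$ when $W$ is fixed. By (P1) and the separability of $\Hp$, one exceptional set serves for all $W$.

{\bf (ii)} By (P2), for $W\in\Hp$ and $s<t$ we have
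\begin{equation}\label{eq:energy}
\big|\|W_t\|-\|W_s\|\big|\le\int_s^t\|\D W_r\|\,\d r.
\end{equation}
Hence the restriction of $\D$ to $\{W\in\Hp:W_0=0\}$ has closed range. The orthogonal complement of the range consists of the defect fields, so the range is $\Lp$. By symmetry the same holds for $\{W_1=0\}$. Given $t_0$ and a test field $U$, solve
\[
\D W^0=\chi_{[t_0,1]}\D U,\quad W^0_0=0,\qquad\qquad\D W^1=\chi_{[0,t_0]}\D U,\quad W^1_1=0.
\]
By \eqref{eq:energy} both fields vanish at $t_0$, so $U-W^0-W^1$ is a parallel transport with value $U_{t_0}$. These values are dense. Again by \eqref{eq:energy}, $V\mapsto V_{t_0}$ is an isometry on the complete space of parallel transports, so it is onto.
\end{proof}

\section{Parallel transport along Sobolev vector fields}
In this section $\X$ is an $\RCD(K,\infty)$ space and $C$ denotes constants depending only on $K$.

\subsection{Estimates for the resolvent}
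Put $Q_\eps(u,\psi):=\int u\psi+\eps\la\nabla u,\nabla\psi\ra\,\d\mm$, so that $Q_\eps(R_\eps f,\psi)=\int f\psi\,\d\mm$. The integration by parts in the next lemma is the one behind the commutator estimate of \cite{AT}.

\begin{lemma}[Localized commutator estimate]\label{le:comm}
Let $b\in W^{1,2}_C(T\X)$ be bounded, with $\dv b\in L^2(\mm)$. Put $Bf:=\la b,\nabla f\ra$ and $g:=|\nabla b|+|\dv b|$.
\begin{itemize}
\item[i)] If $u\in\Test(\X)$ has bounded Laplacian and $\psi\in W^{1,2}(\X)$, then
\begin{equation}\label{eq:rellich}
\Big|\int\psi B\Delta u+\la\nabla Bu,\nabla\psi\ra\,\d\mm\Big|\le2\int g\big(|\nabla u||\nabla\psi|+|\Delta u||\psi|\big)\,\d\mm.
\end{equation}
\item[ii)] Let $f\in W^{1,2}(\X)$ with $|f|\le2$. Put $c:=BR_\eps f-R_\eps Bf$ and $G:=(c^2+\eps|\nabla c|^2)^{1/2}$. Then for every Lipschitz $\eta:\X\to[0,1]$,
\begin{equation}\label{eq:comm}
\int\eta\, G^2\,\d\mm\le C\int\big(\eta+\sqrt\eps\Lip(\eta)\big)g^2\,\d\mm.
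\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
{\bf (i)} By density we can take $\psi\in\Test(\X)$. Integrating by parts twice,
\[
\int\psi B\Delta u\,\d\mm=\int\la\nabla u,\nabla B\psi\ra-\psi\Delta u\dv b\,\d\mm.
\]
By \eqref{eq:prod},
\[
\la\nabla u,\nabla B\psi\ra+\la\nabla Bu,\nabla\psi\ra=B\la\nabla u,\nabla\psi\ra+\la\nabla_{\nabla u}b,\nabla\psi\ra+\la\nabla_{\nabla\psi}b,\nabla u\ra,
\]
and the first term on the right has integral $-\int\la\nabla u,\nabla\psi\ra\dv b\,\d\mm$.

{\bf (ii)} Let $u:=R_\eps f$, so that $u-f=\eps\Delta u$. By \eqref{eq:prod}, $c\in W^{1,2}(\X)$. By \eqref{eq:rellich} and \eqref{eq:res},
\[
|Q_\eps(c,\psi)|=\eps\Big|\int\psi B\Delta u+\la\nabla Bu,\nabla\psi\ra\,\d\mm\Big|\le C\int g\big(|\psi|+\sqrt\eps|\nabla\psi|\big)\,\d\mm.
\]
The choice $\psi=\eta c$ gives
\[
\int\eta G^2\,\d\mm\le C\int\eta gG\,\d\mm+\sqrt\eps\Lip(\eta)\int CgG+G^2\,\d\mm.
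\]
Taking $\eta\equiv1$ we get $\|G\|_2\le C\|g\|_2$. Inserting this in the last term and using Young's inequality we obtain \eqref{eq:comm}.
\end{proof}

It is convenient to use complex valued functions and fields. All linear operations act separately on real and imaginary parts.

\begin{lemma}[Oscillating data]\label{le:osc}
Let $h\in\Test(\X)$, $a:=(1+|\nabla h|^2)^{-1}$ and $\omega_\eps:=e^{ih/\sqrt\eps}$. Then
\[
\sqrt\eps\,\nabla R_\eps(\omega_\eps-1)-i\omega_\eps\, a\nabla h\to0\qquad\text{in }L^2(T\X)\text{ as }\eps\downarrow0.
\]
\end{lemma}
\begin{proof}
We have $a-1\in W^{1,2}\cap L^\infty(\X)$ and $\dv(a\nabla h)\in L^2(\mm)$. Let $v:=a\omega_\eps-1\in W^{1,2}(\X)$. Using $\sqrt\eps\,\nabla\omega_\eps=i\omega_\eps\nabla h$, an integration by parts and $a(1+|\nabla h|^2)=1$, we find
\[
Q_\eps(v,\psi)=\int(\omega_\eps-1)\psi+\eps\,\omega_\eps\la\nabla a,\nabla\psi\ra-i\sqrt\eps\,\omega_\eps\psi\dv(a\nabla h)\,\d\mm
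\]
for every real $\psi\in W^{1,2}(\X)$. Hence $v-R_\eps(\omega_\eps-1)$ has $Q_\eps$-norm $O(\sqrt\eps)$. It remains to note that $\sqrt\eps\,\nabla v=i\omega_\eps a\nabla h+\sqrt\eps\,\omega_\eps\nabla a$.
\end{proof}

\subsection{Existence of the parallel transport}
We consider time dependent vector fields such that
\begin{equation}\label{eq:b}
b\in L^2([0,1],W^{1,2}_C(T\X)),\qquad|b|\in L^\infty([0,1]\times\X),\qquad\dv b\in L^2([0,1]\times\X).
\end{equation}
We write $B_t$ and $g_t$ for the objects associated with $b_t$ in Lemma \ref{le:comm}.

\begin{lemma}[Viscous transport]\label{le:visc}
Assume \eqref{eq:b}. Let $s\in[0,1)$, $\delta>0$ and $\varphi\in W^{1,2}(\X)$ with $|\varphi|\le2$. For every small enough $\sigma>0$ there is $f\in W^{1,2}([s,1],L^2(\mm))\cap L^2([s,1],D(\Delta))$ with
\[
\partial_tf_t+B_tf_t=\sigma\Delta f_t,\qquad f_s=\varphi,\qquad|f|\le2,\qquad\|\sigma\nabla f\|_{L^2([s,1]\times\X)}\le\delta.
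\]
\end{lemma}
\begin{proof}
As $b$ is bounded, Lions' theorem gives a weak solution in $L^2([s,1],W^{1,2}(\X))$. It solves a heat equation with source in $L^2$ and datum in $W^{1,2}$, so it has the stated regularity. Testing with $w:=(\pm f-2)^+$ gives $\frac\d{\d t}\|w\|_2^2\le(2\sigma)^{-1}\|b\|_\infty^2\|w\|_2^2$, whence $|f|\le2$. Finally,
\[
\frac\d{\d t}\|f_t\|_2^2+2\sigma\|\nabla f_t\|_2^2=\int f_t^2\dv b_t\,\d\mm\le\|f_t\|_2^2+\|\dv b_t\|_2^2,
\]
so $\sigma\int_s^1\|\nabla f_t\|_2^2\,\d t$ is bounded independently of $\sigma$.
\end{proof}

\begin{theorem}[Existence along Sobolev vector fields]\label{thm:flow}
Let $\X$ be an $\RCD(K,\infty)$ space, let $b$ satisfy \eqref{eq:b}, and let $\ppi$ be a test plan with $\ppi'_t=\e_t^*b_t$ for a.e.\ $t$. Then $\ppi$ admits parallel transport, and $\Hp=\Wp$.
\end{theorem}
\begin{proof}
The plan is Lipschitz because $b$ is bounded. The second claim follows from the first by \cite[Section 4.1.2]{GP}. The assumptions are invariant under time reversal, so by Lemma \ref{le:dual} it is enough to show that any defect field $Z$ vanishes.

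Fix $s<1$ for which \eqref{eq:defect} holds, and $h\in\Test(\X)$. For each $\eps$ apply Lemma \ref{le:visc}, with $\delta=\eps$, to the real and imaginary parts of $\omega_\eps-1$, and call $f$ the resulting complex solution. Put $u_t:=R_\eps f_t$ for $t\ge s$ and $u_t:=u_s$ for $t<s$. Then $u\in W^{1,2}([0,1],D(\Delta))$, so the real and imaginary parts of
\[
W^\eps_t:=\sqrt\eps\,\e_t^*\nabla u_t
\]
are in $\Hp$. For $t>s$ we have $\partial_tu+Bu=(BR_\eps f-R_\eps Bf)+\sigma\Delta R_\eps f$. Taking the gradient and using \eqref{eq:prod} and \eqref{eq:res} we get
\begin{equation}\label{eq:DW}
|\D W^\eps_t|=\sqrt\eps\,|\nabla\partial_tu_t+\nabla_{b_t}\nabla u_t|\circ\e_t\le(G^\eps_t+Cg_t+r^\eps_t)\circ\e_t.
\end{equation}
Here $G^\eps_t$ is the sum of the functions $G$ of Lemma \ref{le:comm} for the two parts of $f_t$, and $r^\eps:=\sqrt\eps\,\sigma|\nabla\Delta R_\eps f|$. By the spectral theorem $\eps\Delta R_\eps$ does not increase the Dirichlet energy, so $\|r^\eps\|_{L^2([s,1]\times\X)}\le2\sqrt\eps$.

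By \eqref{eq:comm}, along some sequence $\eps\downarrow0$ the functions $G^\eps$ converge weakly in $L^2([s,1]\times\X)$ to some $G$. Moreover $\int_I\int\eta G^2\le C\int_I\int\eta g^2$ for every interval $I\subset[s,1]$ and every Lipschitz $\eta:\X\to[0,1]$. Therefore $G\le Cg$ a.e.

Now use $W^\eps$ in \eqref{eq:defect}, take the modulus and integrate over a Borel set $A$ of curves. We pass to the limit on the left by Lemma \ref{le:osc}, recalling that $|\omega_\eps|=1$. On the right we use \eqref{eq:DW} and the fact that composition with $(t,\gamma)\mapsto(t,\gamma_t)$ is bounded, hence weakly continuous, between the $L^2$ spaces. As $A$ is arbitrary, we obtain
\[
\frac{|\la Z_s,\e_s^*\nabla h\ra|}{1+|\e_s^*\nabla h|^2}\le C\int_s^1|Z_t|\,g_t\circ\e_t\,\d t\qquad\ppi\text{-a.e.}
\]
The right hand side does not depend on $h$. Hence the inequality persists if $\e_s^*\nabla h$ is replaced by $\sum_j\chi_{A_j}\e_s^*\nabla h_j$, with $(A_j)$ a finite partition. By density it holds for any element of $\e_s^*L^2(T\X)$. Choosing $Z_s/|Z_s|$, set to $0$ where $Z_s=0$, we get
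\[
|Z_s|\le2C\int_s^1|Z_t|\,g_t\circ\e_t\,\d t\qquad\ppi\text{-a.e., for a.e.\ }s.
\]
For $\ppi$-a.e.\ $\gamma$, both $t\mapsto|Z_t|(\gamma)$ and $t\mapsto g_t(\gamma_t)$ are in $L^2(0,1)$. Gronwall's lemma gives $Z=0$.
\end{proof}

\subsection{Constancy of the dimension}
The argument of \cite{GP} uses geodesic plans, which are not available to us. We replace them with flows of test vector fields.

\begin{theorem}[Constant dimension]\label{thm:dim}
Let $\X$ be an $\RCD(K,\infty)$ space and $(E_i)_{i\in\mathbb N\cup\{\infty\}}$ the dimensional decomposition of $L^2(T\X)$. Then one of the sets $E_i$ has full measure.
\end{theorem}
\begin{proof}
Let $E$ be one of the $E_i$. Take $f,\eta\in\Test(\X)$ with $\Delta f$ bounded, and put $q:=3\la\nabla\eta,\nabla f\ra+\eta\Delta f\in W^{1,2}\cap L^\infty(\X)$, so that $\dv(\eta^3\nabla f)=\eta^2q$. We claim that
\begin{equation}\label{eq:inv}
\int_E3\eta^2\la\nabla\eta,\nabla f\ra+\eta^3\Delta f\,\d\mm=0.
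\end{equation}
By homogeneity assume $\|\eta\|_2=1$ and $|q|\le1/2$. The probability densities $\rho_t:=\eta^2(1-tq)$ solve the continuity equation with the field $b_t:=(1-tq)^{-1}\eta\nabla f$, which satisfies \eqref{eq:b}. The superposition principle \cite[Sections 7 and 9]{AT} provides a test plan with $(\e_t)_*\ppi=\rho_t\mm$ and $\ppi'_t=\e_t^*b_t$.

By Theorem \ref{thm:flow}, parallel transport is an isomorphism between the modules $\e_0^*L^2(T\X)$ and $\e_1^*L^2(T\X)$. Since pullback preserves the local dimension \cite[Section 4.1.2]{GP}, we have $\chi_E(\gamma_0)=\chi_E(\gamma_1)$ for $\ppi$-a.e.\ $\gamma$. Thus $\int_E\rho_0\,\d\mm=\int_E\rho_1\,\d\mm$, which is \eqref{eq:inv}.

By heat flow regularization, \eqref{eq:inv} extends to Lipschitz $\eta$ with bounded support. Let $\varphi$ be Lipschitz with bounded support and $f:=\int_0^1P_t\varphi\,\d t$. Then $|\nabla f|$ and $\Delta f=P_1\varphi-\varphi$ are integrable, so we can let $\eta\uparrow1$ and get $\int_EP_1\varphi\,\d\mm=\int_E\varphi\,\d\mm$. Hence $\chi_E=P_1\chi_E$ has a continuous representative. As $\X$ is connected, $\chi_E$ is a.e.\ constant.
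\end{proof}

\section{The singular set in codimension one}
From now on $\X$ is an $\RCD(K,N)$ space with $1<N<\infty$. Put $\X_{x,r}:=(\X,\sfd/r,\mm/\mm(B_r(x)),x)$. All pointed spaces are normalized so that the unit ball has mass one, and convergence is meant in the pointed measured Gromov--Hausdorff sense. We regard $\R^k$ and $\HH^k:=\R^{k-1}\times[0,\infty)$ as pointed at the origin and equipped with a multiple of the Lebesgue measure. Let $\mathcal R_k$ be the set of points whose only tangent is $\R^k$.

\begin{definition}[Boundary]
$\partial\X$ is the Borel set of points at which $\HH^k$ is a tangent for some $k\ge1$.
\end{definition}

We shall use the following known facts.
\begin{itemize}
\item[(F1)] $\X$ is locally uniformly doubling, supports a Poincar\'e inequality \cite{Ra} and has cut-off functions in $\Test(\X)$ with bounded Laplacian \cite{MN}. For Lipschitz $u$ one has $|\nabla u|=\lip u$ a.e.\ \cite{Ch}.
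\item[(F2)] Normalized $\RCD(K,N)$ spaces form a compact class. Along converging spaces, $P_t$ turns strong $L^2$ convergence into strong $W^{1,2}$ convergence, and the latter implies strong $L^1$ convergence of scalar products of gradients. Converging equi-Lipschitz functions with equibounded Laplacians converge locally strongly in $W^{1,2}$ \cite{GMS,AH,AH2}.
\item[(F3)] If an $\RCD(0,N)$ space carries $k$ harmonic functions with a.e.\ orthonormal gradients, then it is a product $\R^k\times\Y$, with these functions as coordinates and $\Y$ a point or an $\RCD(0,N)$ space \cite{G13}, \cite[Lemma 1.21]{ABS}.
\item[(F4)] There is an integer $n\ge1$, the essential dimension, such that $\mm(\X\setminus\mathcal R_n)=0$ and $L^2(T\X)$ has dimension $n$. The measure $\mm$ vanishes on $\mathcal H^n$-null sets \cite{BS,GP2}. The essential dimension is lower semicontinuous under convergence \cite{Ki}.
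\item[(F5)] Geodesics do not branch \cite{De}. If $K=0$ and $n=1$, the space is an interval (possibly unbounded) or a circle, and $\mm=w\mathcal H^1$ with $w^{1/(N-1)}$ locally concave \cite{KL}.
\end{itemize}

\subsection{Frostman measures}
Let $\Hh$ be the Hausdorff measure built with the gauge $h(B_r(x)):=\mm(B_r(x))/r$. A Radon measure $\mu\geq0$ is a \emph{Frostman measure}, with constant $\Lambda$, if $\mu(B_r(x))\le\Lambda\,h(B_r(x))$ for all $x\in\X$ and $r\le1$. In this case Fubini's theorem and doubling give
\begin{equation}\label{eq:fub}
\int\fint_{B_r(x)}g\,\d\mm\,\d\mu(x)\le\frac{C\Lambda}r\int g\,\d\mm\qquad\text{for }g\ge0,\ r\le1,
\end{equation}
with $C=C(K,N)$. Apply this to $g=|\nabla u|^2$, with $u\in W^{1,2}(\X)$, and sum the Poincar\'e inequality over dyadic radii. It follows that $\mu$-a.e.\ $x$ is a Lebesgue point of $u$, and that the Lebesgue value $\bar u(x)$ satisfies
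\begin{equation}\label{eq:trace}
\int\Big(\fint_{B_r(x)}|u-\bar u(x)|\,\d\mm\Big)^2\d\mu(x)\le C\Lambda\, r\,\|\nabla u\|_2^2\qquad\text{for }r\le1.
\end{equation}
In particular the \emph{trace} $u\mapsto\bar u$ is continuous from $W^{1,2}(\X)$ to $L^2(\mu)$.

The next lemma is a form of the duality between plans and modulus, compare \cite{ADS}.

\begin{lemma}[Sets avoided by test plans]\label{le:null}
For a Borel set $E\subset\X$ the following are equivalent:
\begin{itemize}
\item[a)] $\Hh(E)=0$;
\item[b)] $\mu(E)=0$ for every Frostman measure $\mu$;
\item[c)] for every Lipschitz test plan $\ppi$, $\ppi$-a.e.\ curve avoids $E$.
\end{itemize}
\end{lemma}
\begin{proof}
(a)$\Rightarrow$(b) is clear.

(b)$\Rightarrow$(c). The set of curves meeting $E$ is analytic. On it select, in a $\ppi$-measurable way, a point of $E$ on each curve, and let $\mu$ be the image of $\ppi$ under this selection. An $L$-Lipschitz curve meeting $B_r(x)$ stays in $B_{2r}(x)$ for a time at least $r/(1+L)$. Hence $\mu(B_r(x))\le C\mm(B_{2r}(x))/r$. So $\mu$ is a Frostman measure concentrated on $E$, and it vanishes.

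(c)$\Rightarrow$(a). By \cite{HK}, the $BV$-capacity is a Choquet capacity with the same null sets as $\Hh$ and as the Sobolev $1$-capacity (we only need this locally). So if $\Hh(E)>0$, there is a compact $F\subset E$ of positive $1$-capacity. Take $F$ and $\ell>0$ so small that $U:=\{\sfd(\cdot,F)\le\ell\}\ne\X$. By the Poincar\'e inequality there is $c>0$ with $\int\lip v\,\d\mm\ge c$ for all Lipschitz $v$ equal to $1$ on $F$ and to $0$ outside $U$.

Let $\mathcal K$ be the compact set of $\ell$-Lipschitz curves on $[0,1]$ starting in $F$. Given a bounded continuous $g>0$, put $\lambda:=\min_{\gamma\in\mathcal K}\int_0^1g(\gamma_t)\,\d t$, and let $u(y)$ be the infimum of the line integrals of $g$ along curves from $F$ to $y$. Then $\lip u\le g$, and $u\ge\ell\lambda$ outside $U$. The choice $v:=(1-u/(\ell\lambda))^+$ gives $c\ell\lambda\le\int_Ug\,\d\mm$. By the minimax theorem there is a probability measure $\boldsymbol\eta$ on $\mathcal K$ with $\int_0^1(\e_t)_*\boldsymbol\eta\,\d t\le(c\ell)^{-1}\mm$.

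Let $\ppi$ be the law of $t\mapsto\gamma_{|t-a|}$, where $\gamma$ has law $\boldsymbol\eta$ and $a$ is independent and uniform in $[0,1]$. Then $(\e_t)_*\ppi\le2(c\ell)^{-1}\mm$ for all $t$, and $\ppi$-a.e.\ curve meets $E$.
\end{proof}

\subsection{The rank}
Fix a countable $\mathbb Q$-vector space $\mathcal D\subset\Test(\X)$ of functions with bounded Laplacian which is dense in $D(\Delta)$. Let $\X_*$ be the set of $x$ such that, for all $f,g\in\mathcal D$, the function $\la\nabla f,\nabla g\ra$ has a Lebesgue value $\Gamma_x(f,g)$ at $x$ and
\begin{equation}\label{eq:dini}
\int_0^1\fint_{B_r(x)}\big|\la\nabla f,\nabla g\ra-\Gamma_x(f,g)\big|\,\d\mm\,\frac{\d r}r<\infty.
\end{equation}
By \eqref{eq:trace} and Lemma \ref{le:null}, $\Hh(\X\setminus\X_*)=0$.

\begin{definition}[Rank]
For $x\in\X_*$, $\rk(x)$ is the supremum of the ranks of the matrices $(\Gamma_x(f_a,f_b))_{a,b}$ with $f_a\in\mathcal D$. A Frostman measure $\mu$ has \emph{rank at most $k$} if $\rk\le k$ $\mu$-a.e.
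\end{definition}

By (F4), $\rk=n$ $\mm$-a.e. If $f_j\to f$ in $D(\Delta)$, then $|\nabla(f_j-f)|\to0$ in $W^{1,2}(\X)$, so its trace tends to $0$ in $L^2(\mu)$. Hence $\mu$ has rank at most $k$ if and only if $\det(\la\nabla f_a,\nabla f_b\ra)_{a,b=0}^k$ has zero trace for all $f_0,\dots,f_k\in\Test(\X)$, and it is enough to check this on a dense set. In particular the notion does not depend on $\mathcal D$. If $\mu$ has rank $0$, then $|\nabla f|$ has zero trace for all $f\in D(\Delta)$.

\begin{lemma}[Stability of the rank]\label{le:stab}
Let $\X_j\to\X_\infty$ be $\RCD(K,N)$ spaces. Let $\mu_j$ be Frostman measures on $\X_j$, with bounded constants and rank at most $k$, converging weakly to $\mu_\infty$. Then $\mu_\infty$ is a Frostman measure of rank at most $k$.
\end{lemma}
\begin{proof}
The Frostman bound passes to the limit. On $\X_\infty$ it is enough to consider $f_a=P_t\varphi_a$, $a=0,\dots,k$, with $\varphi_a\in L^2\cap L^\infty$. Approximate $\varphi_a$ strongly in $L^2$ by equibounded functions on $\X_j$ and apply $P_t$. By (F2), the corresponding Gram determinants $J_j\ge0$ converge strongly in $L^1$ to the Gram determinant $J$ of the $f_a$. They are bounded in $W^{1,2}$ and have zero trace. So for any continuous compactly supported $\zeta\ge0$ on a space realizing the convergence, \eqref{eq:trace} gives
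\[
\int\zeta(x)\fint_{B_r(x)}J_j\,\d\mm_j\,\d\mu_j(x)\le C\sqrt r,
\]
with $C$ independent of $j$ and $r$. Spheres being negligible, the averages converge along any sequence $x_j\to x$. We let $j\to\infty$ and then $r\downarrow0$ to see that $J$ has zero trace.
\end{proof}

The use of Hessian bounds to get splittings outside an $\Hh$-negligible set goes back to Cheeger and Colding \cite{CC}; see \cite{BPS0} for $\RCD$ spaces. We need the following version.

\begin{lemma}[Rank and tangents]\label{le:split}
Let $f_1,\dots,f_k\in\mathcal D$ and $E\subset\X_*$. Assume that on $E$ the matrices $(\Gamma_x(f_a,f_b))$ have bounded inverses, and that $\fint_{B_r(x)}|\la\nabla f_a,\nabla f_b\ra-\Gamma_x(f_a,f_b)|\,\d\mm\to0$ uniformly as $r\downarrow0$. Then every limit of spaces $\X_{x_j,r_j}$, with $x_j\in E$ and $r_j\downarrow0$, has the form $\R^k\times\Y$. Moreover:
\begin{itemize}
\item[i)] $\rk\le n$ on $\X_*$, and $\{\rk=n\}\subset\mathcal R_n$;
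\item[ii)] if $\rk(x)=k$ and $\R^k$ is a tangent at $x$, then $x\in\mathcal R_k$.
\end{itemize}
\end{lemma}
\begin{proof}
After a linear change depending on $j$, assume $\Gamma_{x_j}(f_a,f_b)=\delta_{ab}$. The functions $(f_a-f_a(x_j))/r_j$ are equi-Lipschitz on $\X_{x_j,r_j}$ and their Laplacians tend to $0$ uniformly. By (F2) they subconverge to harmonic functions with orthonormal gradients, and (F3) applies. Claim (i) follows from the lower semicontinuity in (F4).

For (ii), fix a distance $\sf D$ inducing the convergence of spaces. By compactness there is $\delta_0>0$ with ${\sf D}(\R^k\times\Y,\R^k)>\delta_0$ whenever ${\rm diam}\,\Y\ge1$. The function $\phi(r):={\sf D}(\X_{x,r},\R^k)$ is continuous and $\liminf_{r\downarrow0}\phi(r)=0$. If $x\notin\mathcal R_k$, there are $\delta\in(0,\delta_0)$ and $r_j<s_j\to0$ with $\phi(r_j)\to0$, $\phi(s_j)=\delta$ and $\phi\le\delta$ on $[r_j,s_j]$. Along a subsequence $\X_{x,s_j}\to\R^k\times\Y$, where $\Y$ is not a point. Then $r_j/s_j\to0$, for otherwise this limit would be a rescaling of $\R^k$. So all dilations of $\R^k\times\Y$ are within distance $\delta$ of $\R^k$, against the choice of $\delta_0$.
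\end{proof}

\begin{lemma}[Blow-up of a Frostman measure]\label{le:blow}
Let $\mu\ne0$ be a Frostman measure of rank at most $k$, concentrated on a compact set $E$. There are $x_j\in E$ and $r_j\to0$ such that $\X_{x_j,r_j}$ converges to a space carrying a compactly supported Frostman probability measure $\mu'$ of rank at most $k$. Every point of $\supp\mu'$ is a limit of points of $E$.
\end{lemma}
\begin{proof}
Let $\theta_j\in(0,\infty)$ be the supremum of $\mu(B_r(x))/h(B_r(x))$ over $x\in E$ and $r\le1/j$. Pick one such ball $B_j=B_{r_j}(x_j)$ with ratio at least $\theta_j/2$, and put $\mu_j:=\mu|_{B_j}/\mu(B_j)$. In $\X_{x_j,r_j}$ this measure satisfies the Frostman bound with constant $2$ on balls centered in $E$. By doubling it does so on all balls, with a uniform constant. Now pass to a subsequence and apply Lemma \ref{le:stab}.
\end{proof}

\subsection{Measures of rank zero}
The following rigidity statement is the core of this section. Its model is $\Y=[0,\infty)$ with $\beta(y)=y$.

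\begin{proposition}[Rigidity]\label{prop:rigid}
Let $(\Y,\sfd,\mm)$ be an $\RCD(0,N)$ space and $\beta$ a $1$-Lipschitz function with $|\nabla\beta|=1$ a.e. Assume that its distributional Laplacian is a Frostman measure $\nu\ne0$ of rank $0$. Then $\supp\nu$ is a single point, at which $\HH^1$ is a tangent.
\end{proposition}
\begin{proof}
Put $Bf:=\la\nabla\beta,\nabla f\ra$. By continuity of the trace,
\begin{equation}\label{eq:nu}
\int B\varphi\,\d\mm=-\int\bar\varphi\,\d\nu\qquad\text{for all }\varphi\in W^{1,2}(\Y)\text{ with compact support}.
\end{equation}

\noindent{\bf Step 1.} We claim that
\begin{equation}\label{eq:rel0}
\int\Delta f\,Bf\,\d\mm=0\qquad\text{for every }f\in D(\Delta).
\end{equation}
By density, take $f\in\Test(\Y)$ with compact support. Then $\psi:=|\nabla f|\in W^{1,2}\cap L^\infty(\Y)$ has compact support and zero trace.

Define $\beta_\eps:=R_\eps\beta$ through the heat kernel. It is $1$-Lipschitz, $|\beta_\eps-\beta|\le C\sqrt\eps$, and its Laplacian is the Lipschitz function $\kappa:=(\beta_\eps-\beta)/\eps$. In particular $\beta_\eps$ is locally a test function. Since $|\nabla\beta_\eps|\le1=|\nabla\beta|$, the weak convergence of $\nabla\beta_\eps$ to $\nabla\beta$ is strong in $L^2_{loc}$. For Lipschitz $\eta$ with compact support,
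\[
\eps\int\eta\kappa^2\,\d\mm=-\int\big\la\nabla\big(\eta(\beta_\eps-\beta)\big),\nabla\beta_\eps\big\ra\,\d\mm\to0.
\]
Thus $\eps\kappa^2$ is uniformly bounded and tends to $0$ in $L^1_{loc}$. Test the equation $\eps\Delta\kappa=\kappa\mm-\nu$ with $\kappa\psi^2$, whose trace is zero. We get
\begin{equation}\label{eq:kappa}
\int\kappa^2\psi^2\,\d\mm=-\eps\int\psi^2|\nabla\kappa|^2+2\kappa\psi\la\nabla\kappa,\nabla\psi\ra\,\d\mm\le\int\eps\kappa^2|\nabla\psi|^2\,\d\mm\to0.
\end{equation}
Next, $\la\nabla\beta_\eps,\nabla\kappa\ra=B\kappa+\eps|\nabla\kappa|^2\ge B\kappa$, and $\int B(\kappa\psi^2)\,\d\mm=0$ by \eqref{eq:nu}. So the Bochner inequality \cite[Theorem 3.3.8]{G18} gives
\begin{equation}\label{eq:boch}
\int\psi^2|\Hess\beta_\eps|^2\,\d\mm\le-\int\psi\big\la\nabla\psi,\nabla|\nabla\beta_\eps|^2\big\ra\,\d\mm+2\int\kappa\psi B\psi\,\d\mm.
\end{equation}
The last term tends to $0$ by \eqref{eq:kappa}. As $|\nabla|\nabla\beta_\eps|^2|\le2|\Hess\beta_\eps|$, it follows that $\psi|\Hess\beta_\eps|$ is bounded in $L^2$. Hence $\psi|\nabla\beta_\eps|^2$ converges to $\psi$ weakly in $W^{1,2}$, and
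\[
\psi\nabla|\nabla\beta_\eps|^2=\nabla\big(\psi|\nabla\beta_\eps|^2\big)-|\nabla\beta_\eps|^2\nabla\psi\rightharpoonup0\qquad\text{in }L^2(T\Y).
\]
Going back to \eqref{eq:boch} we find that $\psi|\Hess\beta_\eps|\to0$ in $L^2$. Together with \eqref{eq:kappa}, this gives \eqref{eq:rel0} as the limit of
\[
\int\Delta f\la\nabla\beta_\eps,\nabla f\ra\,\d\mm=\int\tfrac12\kappa\psi^2-\Hess\beta_\eps(\nabla f,\nabla f)\,\d\mm.
\]

\noindent{\bf Step 2.} Suppose that there are disjoint compact sets $A_1,A_2$ with $\nu(A_i)>0$. For small $r$ put
\[
\zeta_i:=\int_{A_i}\frac{\chi_{B_r(x)}}{\mm(B_r(x))}\,\d\nu(x),\qquad f_i:=(1-\Delta)^{-1}\zeta_i.
\]
Each $\zeta_i$ is bounded, so $f_i$ is Lipschitz and non-negative. By \eqref{eq:trace}, $\zeta_i$ is bounded in the dual of $W^{1,2}$ uniformly in $r$, so $f_i$ is bounded in $W^{1,2}$. Since the heat kernel is positive and continuous, $f_1,f_2\ge c>0$ on $A_1$, with $c$ independent of $r$. Polarize \eqref{eq:rel0} and apply \eqref{eq:nu} to $f_1f_2$, using cut-offs:
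\begin{equation}\label{eq:two}
\int\zeta_1Bf_2+\zeta_2Bf_1\,\d\mm=\int B(f_1f_2)\,\d\mm=-\int f_1f_2\,\d\nu\le-c^2\nu(A_1).
\end{equation}
Let $\eta$ be a cut-off as in (F1), equal to $1$ near $A_1$ and to $0$ near $A_2$. For small $r$ we have $\eta\zeta_2=0$, so $\Delta(\eta f_2)=\eta f_2+2\la\nabla\eta,\nabla f_2\ra+f_2\Delta\eta$ is bounded in $L^2$. Hence $|\nabla(\eta f_2)|$ is bounded in $W^{1,2}$. It has zero trace, so by \eqref{eq:trace}
\[
\Big|\int\zeta_1Bf_2\,\d\mm\Big|\le\int_{A_1}\fint_{B_r(x)}|\nabla(\eta f_2)|\,\d\mm\,\d\nu(x)\le C\sqrt r.
\]
The same holds with the indices exchanged, and this contradicts \eqref{eq:two}. So $\supp\nu$ is a point $o$, and the Frostman bound gives $\mm(B_r(o))\ge cr$ for $r\le1$.

\medskip
\noindent{\bf Step 3.} We deduce that $\Y$ is one dimensional; compare \cite{Ho} for Ricci limits. Let $p$ be the midpoint of a non-constant geodesic issuing from $o$, and $R:=\sfd(o,p)$. For $t\le1/2$, let $S_t$ be the set of $t$-intermediate points of geodesics from $B_r(o)$ to $p$. The measure contraction property gives $\mm(S_t)\ge2^{-N}cr$. On $S_t$ we have $|\sfd_p-(1-t)R|<r$ and $\sfd_o+\sfd_p\le R+2r$. Taking $t$ among the multiples of $2r/R$ we obtain at least $R/(4r)$ disjoint sets. Letting $r\downarrow0$ we find
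\[
\mm(\{\sfd_o+\sfd_p=R\})\ge2^{-N-2}cR.
\]
By non-branching this set is a segment, so $\Y$ has essential dimension $1$. In the description (F5), the bound $\mm(B_r(o))\ge cr$ forces $w$ to have a positive limit at $o$. Thus the tangent at $o$ is $\R$ or $\HH^1$. By Lemma \ref{le:blow} it carries a non-zero Frostman measure of rank $0$, so it is not $\R$.
\end{proof}

\subsection{The structure theorem}
\begin{theorem}[Singular points in codimension one]\label{thm:structure}
Let $\X$ be an $\RCD(K,N)$ space of essential dimension $n$. The sets $\partial\X$, $\X\setminus\mathcal R_n$ and $\{\rk<n\}$ coincide up to $\Hh$-negligible sets.
\end{theorem}
\begin{proof}
By Lemma \ref{le:split}, $\partial\X\subset\X\setminus\mathcal R_n\subset\{\rk<n\}\cup(\X\setminus\X_*)$. If the statement fails, by Lemma \ref{le:null} there are $k<n$ and a Frostman measure $\mu\ne0$ concentrated on $\{\rk=k\}\setminus\partial\X$. At $\mu$-a.e.\ point $\R^k$ is not a tangent. This is obvious for $k=0$, and follows from Lemma \ref{le:split}(ii) and Proposition \ref{prop:low} otherwise.

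By Egorov's theorem we can restrict $\mu$ to a compact set $E$ of positive measure on which the assumptions of Lemma \ref{le:split} hold, and such that the spaces $\X_{x,r}$, for $x\in E$ and $r$ below a fixed radius, stay at a definite distance from $\R^k$ and $\HH^{k+1}$. Let $\mathcal T$ be the family of limits of $\X_{x_j,r_j}$, with $x_j\in E$ and $r_j\to0$. It is closed and invariant under rescaling, its elements split off $\R^k$, and
\begin{equation}\label{eq:T}
\R^k\notin\mathcal T,\qquad\HH^{k+1}\notin\mathcal T.
\end{equation}

\noindent{\bf First blow-up.} Lemma \ref{le:blow} gives a space $\R^k\times\Y\in\mathcal T$ with a measure $\mu'$ of rank at most $k$. By \eqref{eq:T}, $\Y$ is not a point. Let $\mu_\Y$ be the projection of $\mu'$ on $\Y$. Since points of $\supp\mu'$ are limits of points of $E$,
\begin{equation}\label{eq:TY}
\R^k\times\Y_{y,r}\in\mathcal T\qquad\text{for all }y\in\supp\mu_\Y,\ r>0.
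\end{equation}
Covering $\supp\mu'\cap(\R^k\times B_r(y))$ with $Cr^{-k}$ balls of radius $2r$ shows that $\mu_\Y$ is a Frostman measure. It has rank $0$. Indeed, given $f\in\Test(\Y)$, the functions $z_1,\dots,z_k,f(y)$ agree near $\supp\mu'$ with test functions on the product, and their Gram determinant is $|\nabla f|^2(y)$.

\medskip
\noindent{\bf Second blow-up.} Choose a compact set $F\subset\supp\mu_\Y$ of points of rank $0$ with $\mu_\Y(F)>0$. Then $\mm_\Y(F)=0$, so we can pick $p\notin F$, and a bounded open set $U\supset F$ with $p\notin\bar U$. By Laplacian comparison \cite{G15}, on $U$ the distributional Laplacian of $-\sfd_p$ is a finite measure $\lambda\ge-C\mm_\Y$. Put $\nu:=\lambda|_F\ge0$ and $\tau:=|\lambda|\,|_{U\setminus F}$. Testing the non-negative measure $\lambda+C\mm_\Y$ with cut-offs of balls, we see that $\nu$ is a Frostman measure. It has rank $0$, being concentrated on $F$.

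By the $5r$-covering lemma, the set of $y\in F$ with $\limsup_{r\downarrow0}\tau(B_r(y))/h(B_r(y))>\delta$ has $\mu_\Y$-measure at most $C\delta^{-1}\tau(U')$ for every open $U'\supset F$, hence zero. So there is a compact $F'\subset F$, with $\mu_\Y(F')>0$, on which this ratio tends to $0$ uniformly. Apply Lemma \ref{le:blow} to $\mu_\Y|_{F'}$. We get $y_j\in F'$ and $r_j\to0$ with $\Y_{y_j,r_j}\to\Y'$, where $\Y'$ carries a Frostman probability measure $\mu''$ of rank $0$.

Up to subsequences, $\beta_j:=(\sfd_p(y_j)-\sfd_p)/r_j$ converges to a $1$-Lipschitz function $\beta$. It grows with unit speed along limits of geodesics directed to $p$, so $|\nabla\beta|=\lip\beta=1$ a.e. In $\Y_{y_j,r_j}$ the Laplacian of $\beta_j$ on $U$ is $\lambda/h(B_{r_j}(y_j))$. By the choice of $F'$, its part outside $F$ tends to $0$ on bounded sets. Its part on $F$ is a Frostman measure of rank $0$ with a uniform constant. By Lemma \ref{le:stab}, this part subconverges to a Frostman measure $\nu'$ of rank $0$. Any compactly supported Lipschitz function on $\Y'$ is a uniform and strong $W^{1,2}$ limit of functions of the same kind with equibounded supports \cite{AH,AH2}. Therefore $\nu'$ is the distributional Laplacian of $\beta$.

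If $\nu'=0$, then $\beta$ is harmonic and agrees with a test function near $\supp\mu''$. This is impossible because $\mu''$ has rank $0$. Hence Proposition \ref{prop:rigid} applies, and $\HH^1$ is a tangent of $\Y'$ at the point of $\supp\nu'$. That point is a limit of points of $F$. By \eqref{eq:TY} we get $\R^k\times\HH^1\in\mathcal T$, contradicting \eqref{eq:T}.
\end{proof}

\section{Parallel transport along arbitrary test plans}
\subsection{A counterexample}
Test vector fields are tangent to the boundary, and this property survives in $\Hp$.

\begin{proposition}[Non-existence]\label{prop:interval}
Let $\X=[0,1]$ with the Lebesgue measure, and let $\ppi$ be the law of $t\mapsto|t-a|$, with $a$ uniform in $[0,1]$. Then $\ppi$ is a Lipschitz test plan, and the only parallel transport along it is zero.
\end{proposition}
\begin{proof}
The curves are $1$-Lipschitz and $(\e_t)_*\ppi\le2\mm$. Vector fields along $\ppi$ are functions $V(a,t)$, and on test fields $\D=\partial_t$. Every $f\in D(\Delta)$ satisfies $f'(0)=0$, so test fields vanish for $t=a$. Hence $V(a,t)=\int_a^t\D V(a,r)\,\d r$ for test fields, and by density for all $V\in\Hp$.
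\end{proof}

\subsection{Characterization of existence}
\begin{theorem}[The boundary is the only obstruction]\label{thm:plans}
Let $\X$ be an $\RCD(K,N)$ space, $N<\infty$, of essential dimension $n$, and let $\ppi$ be a Lipschitz test plan. The following are equivalent:
\begin{itemize}
\item[i)] $\ppi$ admits parallel transport;
\item[ii)] $\ppi$-a.e.\ curve avoids $\partial\X$;
\item[iii)] $\ppi$-a.e.\ curve is contained in $\mathcal R_n$.
\end{itemize}
\end{theorem}
\begin{proof}
By Theorem \ref{thm:structure} and Lemma \ref{le:null}, each of (ii) and (iii) is equivalent to
\begin{equation}\label{eq:full}
\text{for $\ppi$-a.e.\ $\gamma$,}\qquad\rk(\gamma_t)=n\quad\text{for every }t\in[0,1].
\end{equation}

We first note that for $u\in W^{1,2}(\X)$ the function $t\mapsto\bar u(\gamma_t)$ is everywhere defined and continuous, for $\ppi$-a.e.\ $\gamma$. Indeed, take Lipschitz $u_j$ with $\sum_j\|u_j-u\|_{W^{1,2}}<\infty$. For $\ppi$-a.e.\ $\gamma$ the functions $u_j\circ\gamma$ converge in $W^{1,1}(0,1)$, hence uniformly. Also $u_j\to\bar u$ a.e.\ for every Frostman measure, hence at all points of $\ppi$-a.e.\ curve by Lemma \ref{le:null}. In particular, $\ppi$-a.e.\ $\gamma$ lies in $\X_*$, and $t\mapsto\Gamma_{\gamma_t}(f,g)$ is continuous for all $f,g\in\mathcal D$.

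\medskip
\noindent{\bf \eqref{eq:full} implies (i).} The condition is invariant under time reversal, so by Lemma \ref{le:dual} we have to show that any defect field $Z$ is zero. By \eqref{eq:defect}, for $\ppi$-a.e.\ $\gamma$, a.e.\ $s$ and all $f\in\mathcal D$,
\begin{equation}\label{eq:zf}
|\la Z_s,\e_s^*\nabla f\ra|(\gamma)\le L\int_s^1|Z_t|(\gamma)\,|\Hess f|(\gamma_t)\,\d t.
\end{equation}
Fix a typical $\gamma$ and let $t_0$ be the least time such that $|Z_t|(\gamma)=0$ for a.e.\ $t\in[t_0,1]$. Choose $f_1,\dots,f_n\in\mathcal D$ with $(\Gamma_{\gamma_{t_0}}(f_a,f_b))$ invertible. By continuity, the inverse exists and is bounded at nearby times. The module $\Lp$ has dimension $n$, so for a.e.\ $s<t_0$ close to $t_0$,
\[
|Z_s|(\gamma)\le C\sum_a|\la Z_s,\e_s^*\nabla f_a\ra|(\gamma)\stackrel{\eqref{eq:zf}}\le CL\int_s^{t_0}|Z_t|(\gamma)\sum_a|\Hess f_a|(\gamma_t)\,\d t.
\]
By Gronwall's lemma this contradicts the minimality of $t_0$, unless $t_0=0$.

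\medskip
\noindent{\bf (i) implies \eqref{eq:full}.} Transport an orthonormal base of $\e_0^*L^2(T\X)$. By (P2) we get $V^1,\dots,V^n\in\Hp$ which are orthonormal at all times. As $\mathcal D$ is dense in $D(\Delta)$, each $V^a$ is the limit in $\Hp$ of test fields
\[
W^{a,l}_t=\sum_mA^l_{am}(\cdot,t)\,\e_t^*\nabla f^l_m,
\]
where the sums are finite, $f^l_m\in\mathcal D$ and the matrices $A^l$ are bounded. By (P2), along a subsequence and for $\ppi$-a.e.\ $\gamma$, the functions $t\mapsto\la W^{a,l}_t,W^{b,l}_t\ra(\gamma)$ converge to $\delta_{ab}$ in $W^{1,1}(0,1)$, hence in $L^\infty(0,1)$. So for some $l$, depending on $\gamma$, the matrix $M_t:=(\Gamma_{\gamma_t}(f^l_m,f^l_{m'}))$ satisfies $A^lM_t(A^l)^T\ge\frac12{\rm Id}$ for a.e.\ $t$. Thus the $n$-th largest eigenvalue of $M_t$ is bounded away from $0$ for a.e.\ $t$, and by continuity for every $t$.
\end{proof}

\begin{corollary}[Existence along all plans]\label{cor:all}
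On an $\RCD(K,N)$ space, all Lipschitz test plans admit parallel transport if and only if $\Hh(\partial\X)=0$. On a non-collapsed space this happens if and only if $\partial\X=\emptyset$.
\end{corollary}
\begin{proof}
Combine Theorem \ref{thm:plans} with Lemma \ref{le:null}. In the non-collapsed case $\Hh$ is locally comparable to $\mathcal H^{N-1}$, and by \cite{BNS} the set of points with a half-space as tangent is either empty or of positive $\mathcal H^{N-1}$-measure.
\end{proof}

In \cite{CGP} geodesics are treated only away from their endpoints, and it is asked whether this restriction is needed. It is not, and neither is optimality of the plan.

\begin{corollary}[Existence along geodesics]\label{cor:geo}
On an $\RCD(K,N)$ space, every Lipschitz test plan concentrated on geodesics admits parallel transport.
\end{corollary}
\begin{proof}
For $\ppi$-a.e.\ $\gamma$ we have $\gamma_t\in\mathcal R_n$ for $t=0$, for $t=1$ and for a.e.\ $t$. By \cite{De}, metric tangents taken along the same sequence of scales vary continuously in the interior of a geodesic. So at every interior point all tangents are isometric to $\R^n$, and by the splitting theorem they carry the Lebesgue measure. Hence $\gamma$ is contained in $\mathcal R_n$.
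\end{proof}

\appendix
\section{Regular points of lower dimension}
In a recent preprint, Ren \cite{Re} shows that $\mathcal R_k=\emptyset$ for $k\ne n$. Theorem \ref{thm:structure} needs only a weaker statement, of which we give a direct proof for completeness. The first lemma adapts the Green function computation of \cite{BS}; a similar bound for regularized volumes is used in \cite{Re}.

For $t$ in a bounded interval, the Gaussian estimates \cite{JLZ,Da} for the heat kernel $p_t$ give
\begin{equation}\label{eq:gauss}
\big(p_t+\sqrt t\,|\nabla p_t|+t|\Delta p_t|\big)(z,\cdot)\le Cp_{2t}(z,\cdot)\le\frac{C^2}{V_t(z)},\qquad p_t(z,z)\ge\frac1{CV_t(z)},
\end{equation}
where $V_t(z):=\mm(B_{\sqrt t}(z))$. They also show that $z\mapsto p_t(z,\cdot)$ is locally Lipschitz with values in $L^2(\mm)$, and hence, by the semigroup property, in $W^{1,2}(\X)$.

\begin{lemma}\label{le:diag}
Let $f\in\Test(\X)$ and $q_t(y):=p_{2t}(y,y)$. Then $\la\nabla f,\nabla\log q_t\ra$ is bounded in $L^2(\mm)$, uniformly in $t\in(0,4]$.
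\end{lemma}
\begin{proof}
We use the notation of Lemma \ref{le:comm} with $b=\nabla f$. Fix $z\in\X$, $\zeta\in W^{1,2}(\X)$, and put $\varphi:=p_t(z,\cdot)$. The derivative of $s\mapsto\int P_s\zeta\,BP_{t-s}\varphi\,\d\mm$ is, up to sign, the integral in \eqref{eq:rellich} with $u=P_{t-s}\varphi$ and $\psi=P_s\zeta$. Integrating in $s$, using \eqref{eq:gauss} and the arbitrariness of $\zeta$, we get
\[
|BP_t\varphi-P_tB\varphi|\le\frac C{V_t(z)}\,G_t\quad\mm\text{-a.e.},\qquad\text{where }G_t:=\int_0^t\frac{P_{2s}g}{\sqrt{st}}\,\d s.
\]
Note that $\|G_t\|_2\le2\|g\|_2$. As $z\to y$, the value $P_tB\varphi(y)$ tends to $-\frac12\int p_t(y,\cdot)^2\Delta f\,\d\mm$, whose modulus is at most $CP_tg(y)/V_t(y)$. Moreover the function
\[
y\mapsto q_t(y)-2P_t\varphi(y)+q_t(z)=\|p_t(y,\cdot)-p_t(z,\cdot)\|_2^2
\]
has slope $O(\sfd(y,z))$. Letting $z\to y$ in a countable dense set, we obtain $|Bq_t|\le C(G_t+P_tg)/V_t$ a.e. We conclude because $q_t\ge c/V_t$.
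\end{proof}

\begin{proposition}\label{prop:low}
For $1\le k<n$, the set $\mathcal R_k\cap\{\rk=k\}$ is negligible for every Frostman measure.
\end{proposition}
\begin{proof}
For $t\le1$ put $\psi_t:=\log_2(q_t/q_{4t})$. These functions are locally Lipschitz and, by \eqref{eq:gauss}, uniformly bounded. Heat kernels converge along converging spaces \cite{AHT}. Hence, as $t\downarrow0$,
\begin{equation}\label{eq:psi}
\psi_t\to n\quad\mm\text{-a.e.},\qquad\qquad\sup_{B_{2\sqrt t}(x)}|\psi_t-k|\to0\quad\text{for }x\in\mathcal R_k.
\end{equation}
Fix a finite Frostman measure $\mu$ and $f_1,\dots,f_k\in\mathcal D$. Put
\[
g_t:=\sum_a|\la\nabla f_a,\nabla\psi_t\ra|,\qquad I_t(x):=\int_0^1s^{-1/4}\fint_{B_s(x)}g_t\,\d\mm\,\d s.
\]
By Lemma \ref{le:diag}, the Cauchy--Schwarz inequality and \eqref{eq:fub} applied to $g_t^2$, we have $\int I_t\,\d\mu\le C\int_0^1s^{-3/4}\,\d s$. By Fatou's lemma, $\liminf_{t\downarrow0}I_t(x)<\infty$ for $\mu$-a.e.\ $x$. As $\mathcal D$ is countable, it suffices to exclude that such an $x$ lies in $\mathcal R_k\cap\X_*$ with $(\Gamma_x(f_a,f_b))$ invertible.

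Suppose it does. After an affine change, $f=(f_1,\dots,f_k)$ satisfies $f(x)=0$ and $\Gamma_x(f_a,f_b)=\delta_{ab}$. By the proof of Lemma \ref{le:split}, the blow-ups of $f$ at $x$ are isometries of $\R^k$. So $\sfd_x/2\le|f|\le2\sfd_x$ on some ball $B_{r_0}(x)$, $r_0\le1$. Take a smooth $\eta\ge0$ supported in the unit ball of $\R^k$ and equal to $1$ on $\{|z|\le1/2\}$. For $s<r_0/4$ set
\[
A_s(\psi):=s^{-k}\int_{B_{r_0}(x)}\psi\,\eta(f/s)\,\d\mm.
\]
The integrand vanishes outside $B_{2s}(x)$, and $A_s(1)\ge cs^{-k}\mm(B_{2s}(x))$.

With $Y(z):=z\,\eta(z)$ we have $\partial_s\big(s^{-k}\eta(z/s)\big)=-s^{-k-1}(\dv Y)(z/s)$. Since the $\Delta f_a$ are bounded,
\[
\Big|\frac{(\dv Y)(f/s)}s-\sum_a\dv\big(Y^a(f/s)\nabla f_a\big)\Big|\le C\Big(1+\frac{\vartheta}s\Big),\qquad\vartheta:=\sum_{a,b}|\la\nabla f_a,\nabla f_b\ra-\delta_{ab}|.
\]
Integrating by parts in the derivatives of $A_s(\psi_t)$ and $A_s(1)$, we obtain
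\[
\Big|\frac\d{\d s}\frac{A_s(\psi_t)}{A_s(1)}\Big|\le C\fint_{B_{2s}(x)}g_t+1+\frac\vartheta s\,\d\mm,
\]
with $C$ independent of $s$ and $t$. Fix $\rho<r_0/4$ and integrate over $s\in[\sqrt t,\rho]$. By \eqref{eq:psi}, as $t\downarrow0$ the quotient tends to $k$ at $s=\sqrt t$ and to $n$ at $s=\rho$. Therefore
\[
n-k\le C\rho^{1/4}\liminf_{t\downarrow0}I_t(x)+C\rho+C\int_0^{2\rho}\fint_{B_s(x)}\vartheta\,\d\mm\,\frac{\d s}s.
\]
By \eqref{eq:dini} the right hand side tends to $0$ with $\rho$, a contradiction.
\end{proof}

\end{document}
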